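\documentclass[twoside,10pt]{article}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}
\def\R{\mathbb{R}}
\def\cL{\mathcal{L}}
\def\bU{\mathbf{U}}
\def\re{\operatorname{Re}}
\def\hp{\hat\psi}
\def\hf{\hat\phi}

\begin{document}

\title{\bf Instability and Galloping of Viscous Shock Waves for the Compressible Navier-Stokes System of an Ideal Gas}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that viscous shock waves of a one-dimensional ideal polytropic gas can be unstable when the transport coefficients depend on the temperature. For the power laws $\mu=\tilde\mu\theta^\alpha$, $\kappa=\tilde\kappa\theta^\beta$, unstable shocks exist for every $\gamma>1$, every $\beta$ and every prescribed Mach number, once $\alpha$ is large. For $1<\gamma\le2$ they also exist at every constant Prandtl number, with a suitable viscosity law. In both cases the first loss of stability along the Hugoniot curve is invisible to the inviscid theory, and time-periodic shock layers bifurcate there. These are global solutions that never approach the viscous wave pattern.

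\

\noindent{\it Key words and phrases:} viscous shock wave, compressible Navier-Stokes system, instability, Hopf bifurcation, temperature-dependent viscosity
\end{abstract}

\section{Introduction}

In Lagrangian coordinates, a viscous and heat-conducting gas on the line is governed by
\begin{equation}\label{ns}
\left\{
\begin{aligned}
&v_t-u_x=0,\\
&u_t+p_x=\Big(\mu\frac{u_x}{v}\Big)_x,\\
&\Big(e+\frac{u^2}{2}\Big)_t+(pu)_x=\Big(\kappa\frac{\theta_x}{v}+\mu\frac{uu_x}{v}\Big)_x .
\end{aligned}\right.
\end{equation}
The unknowns are the specific volume $v>0$, the velocity $u$ and the temperature $\theta>0$. The gas is ideal and polytropic:
$$
p=\frac{R\theta}{v},\qquad e=c_v\theta,\qquad c_v=\frac{R}{\gamma-1},\qquad \gamma>1 .
$$
The viscosity $\mu$ and the heat conductivity $\kappa$ are positive real-analytic functions of $\theta$ alone. We prescribe
\begin{equation}\label{data}
(v,u,\theta)(x,0)=(v_0,u_0,\theta_0)(x)\to(v_\pm,u_\pm,\theta_\pm)\quad\text{as }x\to\pm\infty .
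\end{equation}
If the two end states coincide, large solutions converge to that state. This was shown by Li and Liang \cite{LL} for constant coefficients, and in \cite{LX,WZ1} for $\kappa=\tilde\kappa\theta^\beta$, $\mu=\tilde\mu\theta^\alpha$ with $\alpha$ zero or small.

For different end states the guiding principle comes from the Euler equations, that is, \eqref{ns} with $\mu=\kappa=0$. Their Riemann solution consists of shocks, rarefaction waves and a contact discontinuity. One expects the solution of \eqref{ns}--\eqref{data} to converge to the viscous version of this pattern. For weak waves and small perturbations this is now a theorem, see \cite{KM,HLM,KVW}. Huang and Wang \cite{HW} asked whether the basic waves and their superpositions remain stable under large perturbations. They proved this for weak contact and rarefaction waves and every $\gamma>1$, and pointed out that their method may not apply to shocks. Their theorem has been carried over to temperature-dependent coefficients in \cite{Liu,WZ2}. Large perturbations of shocks are studied in \cite{ZZ}.

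For shocks of large amplitude the evidence has also favored stability. In barotropic flow they are stable \cite{VY,HH}. For the ideal gas, every shock is stable at the inviscid level. Spectral stability of the viscous profile implies its nonlinear stability \cite{MZ2}. For constant coefficients, the computations of Humpherys, Lyng and Zumbrun \cite{HLZ} indicate spectral stability at all amplitudes.

The opposite possibility has been studied as well. Texier and Zumbrun \cite{TZ} proved that time-periodic, or \emph{galloping}, shocks bifurcate if a simple pair of eigenvalues crosses the imaginary axis transversally; see also \cite{SS}. Barker, Freist\"uhler and Zumbrun \cite{BFZ} asked whether viscosity can destabilize an inviscidly stable shock of a system with a convex entropy, gas dynamics in particular. They found such behavior numerically for an artificially constructed system. They left as a key open question whether the \emph{first} loss of stability, as the amplitude grows, can be of this kind. The aim of this paper is to show that all these phenomena occur for the ideal gas. To our knowledge, no unstable shock of \eqref{ns} was known before.

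\

We first recall the viscous shock wave. We may assume that $u_+=0$ and that the shock moves to the right, with speed $\sigma$. For each Mach number
$$
M=\sigma\sqrt{\frac{v_+}{\gamma p_+}}>1,
$$
the Rankine-Hugoniot conditions determine the left state, and $\theta_-/\theta_+>1$ depends only on $\gamma$ and $M$. By Gilbarg \cite{Gi}, the two states are joined by a traveling wave $(V,U,\Theta)(\xi)$, $\xi=x-\sigma t$, which is unique up to translation. We write $\bU=(v,u,e+u^2/2)$, and $\bar\bU$ for the wave in these variables. Let $\cL$ be the linearization of \eqref{ns} at $\bar\bU$ in the moving frame. It acts in $L^2(\R)^3$ with domain
$$
X=H^1(\R)\times H^2(\R)\times H^2(\R).
$$
The shock is called \emph{spectrally unstable} if $\cL$ has an eigenvalue with positive real part. Our first result is the following.

\begin{theorem}{\bf (Power laws)}\label{th1}
Let
$$
\mu=\tilde\mu\,\theta^\alpha,\qquad \kappa=\tilde\kappa\,\theta^\beta ,
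$$
and let $\gamma>1$, $\beta\in\R$, $\tilde\mu,\tilde\kappa,v_+>0$ and $M>1$ be arbitrary. There is $\vartheta_0>0$ with the following property. For each $\theta_+\in(1-\vartheta_0,1)$ there is $\alpha_0$ such that, for all $\alpha\ge\alpha_0$, the viscous shock with right state $(v_+,0,\theta_+)$ and Mach number $M$ has a positive eigenvalue.
\end{theorem}

\begin{remark}
Constant heat conductivity is included, and $M$ may be as close to $1$ as we wish. The temperature $1$ is distinguished only because $\theta^\alpha$ passes there from small to large values.
\end{remark}

In Theorem \ref{th1} the ratio $\mu/\kappa$ varies strongly across the shock. The second result shows that this is not necessary.

\begin{theorem}{\bf (Constant Prandtl number)}\label{th2}
Let $1<\gamma\le2$ and $\mathrm{Pr}>0$. There is $M_1=M_1(\gamma,\mathrm{Pr})$ with the following property. For every shock with $M\ge M_1$ and every positive analytic function $\mu_0(\theta)$, there are $\theta_1\in(\theta_+,\theta_-)$ and $L>0$ such that the viscous shock for
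\begin{equation}\label{spike}
\mu=\mu_0(\theta)\Big(1+\frac L\varepsilon e^{-(\theta-\theta_1)^2/\varepsilon^2}\Big),\qquad
\kappa=\frac{\gamma c_v}{\mathrm{Pr}}\,\mu
\end{equation}
is spectrally unstable for all small $\varepsilon>0$.
\end{theorem}

The third result draws the nonlinear consequences. It applies in the situations of both preceding theorems.

\begin{theorem}{\bf (Nonlinear instability and galloping)}\label{th3}
Fix $\gamma$, $\mu$, $\kappa$ and the right state. Suppose that the shock with Mach number $M_0$ is spectrally unstable.
\begin{itemize}
\item[(i)] For $M=M_0$, \eqref{ns} has a solution $\bU=\bar\bU(\xi)+w(\xi,t)$ on $t\le0$ such that
$$
\lim_{t\to-\infty}\|w(t)\|_X=0,\qquad \inf_{y\in\R}\|\bU(\cdot,0)-\bar\bU(\cdot-y)\|_{L^\infty}>0 .
$$
Thus the shock is nonlinearly unstable, even modulo translations.
\item[(ii)] There are $M_*\in(1,M_0)$ and $\Omega_*>0$ such that no shock with $M\le M_*$ is spectrally unstable, every shock with $M$ slightly larger than $M_*$ is, and $\pm i\Omega_*$ are eigenvalues at $M=M_*$.
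\item[(iii)] There are $M_n\to M_*$, $\Omega_n\to\Omega_*$ and solutions
$$
\bU_n(x,t)=\bar\bU_n(x-\sigma_nt)+w_n(x-\sigma_nt,t),\qquad t\in\R,
$$
of \eqref{ns}, where $\bar\bU_n$ is the profile with Mach number $M_n$. The function $w_n\in C(\R;X)$ is nonconstant and $2\pi/\Omega_n$-periodic in $t$, and $\sup_t\|w_n(t)\|_X\to0$. For each $n$,
\begin{equation}\label{noconv}
\limsup_{t\to+\infty}\ \inf_{y\in\R}\|\bU_n(\cdot,t)-\bar\bU_n(\cdot-y)\|_{L^\infty}>0 .
\end{equation}
\end{itemize}
\end{theorem}

\begin{remark}
The inviscid shock is stable for every $M$, so (ii) answers the question of \cite{BFZ}. By \eqref{noconv}, the principle that solutions of \eqref{ns}--\eqref{data} converge to the viscous wave pattern is false in the class of power laws, already for a single shock.
\end{remark}

\begin{remark}
We do not estimate $\alpha_0$, and we do not decide whether the periodic solutions are stable. Nothing is asserted about constant coefficients, or about the kinetic exponents $\alpha=\beta\in[\frac12,1]$.
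\end{remark}

We now describe the mechanism behind Theorem \ref{th1}. For large $\alpha$ the profile has three parts. The cold gas in front is inviscid and is preheated by conduction. The hot gas behind is so viscous that it moves rigidly. Between them, a thin layer attached to the isotherm $\theta=1$ carries a velocity jump $\Delta$. This layer turns the kinetic energy $\Delta^2/2$ of each unit of mass into heat. If it runs faster, it releases more heat, which drives the isotherm faster still. At low frequency the heat capacity of the preheated gas outweighs this effect, and at high frequency it does not. Hence a real determinant changes sign.

To prove this we write the eigenvalue problem in flux variables, as in \cite{BHLZ}, and measure all perturbations along isotherms. The derivatives of $\mu$ and $\kappa$ then disappear. Using the temperature as a coordinate and passing to a thin-layer limit are familiar devices in combustion theory, cf.\ \cite{MS}. The main work is a uniform estimate in the hot region, where $\mu$ runs through exponentially many scales. For Theorem \ref{th2} the same variables lead to an explicit delay equation. In Theorem \ref{th3} we do not know that the crossing is simple, so \cite{TZ} cannot be applied. We use instead analyticity in $M$ and the topological approach to Hopf bifurcation of Alexander-Yorke \cite{AY} and Ize \cite{Ize}.

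\

Section 2 collects facts about the profile and its spectrum. Theorems \ref{th1}, \ref{th2} and \ref{th3} are proved in Sections 3, 4 and 5.

\

\emph{Notations.} The letters $c$ and $C$ stand for positive constants, $\|\cdot\|$ is the $L^2$ norm, and $'=d/d\xi$. Replacing $(x,v,\mu,\kappa)$ by $(x/\sigma,\sigma v,\mu/\sigma,\kappa/\sigma)$ leaves \eqref{ns} unchanged, so we assume $\sigma=1$ from now on. Coefficients such as $p$, $\mu$, $\kappa$ are evaluated on the profile.

\section{Preliminaries}

Integrating the traveling wave equations gives $V=v_+-U$ and, with $P=p_++U$,
\begin{equation}\label{prof}
\begin{aligned}
-\frac{\mu U'}{V}&=T:=P-\frac{R\Theta}{V},\\
-\frac{\kappa\Theta'}{V}&=Q:=c_v(\Theta-\theta_+)-p_+U-\frac{U^2}{2}.
\end{aligned}
\end{equation}
Thus $T$ is the viscous pressure, $P$ the total pressure and $Q$ the heat flux. Moreover,
\begin{equation}\label{TQ}
VT+(\gamma-1)Q=\frac{\gamma+1}{2}\,U(u_--U).
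\end{equation}

\begin{lemma}\label{lprof}
The left state is a saddle of \eqref{prof}, and the right state is a stable node with distinct eigenvalues. The profile satisfies $T>0$ and $Q>0$. As $\xi\to\pm\infty$, the quotients $T/|U-u_\pm|$ and $Q/|U-u_\pm|$ converge exponentially to positive limits. If it is normalized by $U(0)=u_-/2$, the profile is an analytic function of $M$ with values in $C_b^3(\R)$.
\end{lemma}

\textbf{Proof}: The phase portrait is described in \cite{Gi}. At both equilibria the linearized matrix has positive off-diagonal entries. So its eigenvalues are real and distinct, and the monotone orbit is tangent to the eigenvector with positive components. This gives the limits. Analyticity follows from the stable manifold theorem with parameters. \hfill$\Box$

\

Let $e^{\lambda t}(\phi,\psi,\zeta)(\xi)$ be a perturbation of $(V,U,\Theta)$. The perturbations of $P$ and $Q$ are
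\begin{equation}\label{dPQ}
\delta P=\frac{R\zeta-P\phi-\mu\psi'}{V}+T\frac{\mu_\theta}{\mu}\zeta,\qquad
\delta Q=-\frac{\kappa\zeta'+Q\phi}{V}+Q\frac{\kappa_\theta}{\kappa}\zeta .
\end{equation}
Set $A=\delta P-\psi$, $B=\phi+\psi$ and $H=\delta Q+P\psi-c_v\zeta$. The perturbation of the flux of $\bU$ in the moving frame is $(-B,A,H+UA)$. The eigenvalue problem for $\cL$ becomes
\begin{equation}\label{eig}
A'=-\lambda\psi,\qquad B'=\lambda\phi,\qquad H'=-\lambda c_v\zeta-U'A .
\end{equation}
Together with \eqref{dPQ}, this is a first order system for $(A,B,H,\zeta,\psi)$.

\begin{lemma}\label{lspec}
Let $\re\lambda\ge0$ and $\lambda\neq0$.
\begin{itemize}
\item[(i)] The solutions of \eqref{eig} that decay at $+\infty$ form a space of dimension $2$, and those that decay at $-\infty$ a space of dimension $3$. Both spaces are analytic in $\lambda$, and $\lambda-\cL$ is Fredholm of index zero. Each mode $e^{r\xi}$ of a limiting system satisfies
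\begin{equation}\label{rate}
\re\lambda\le C|\re r|+C\big(\mu(\theta_\pm)+\kappa(\theta_\pm)\big)|\re r|^2,
\end{equation}
with $C$ independent of $\mu$ and $\kappa$.
\item[(ii)] Locally uniformly in $M$, large $\lambda$ are not eigenvalues, and they satisfy $\|(\lambda-\cL)^{-1}f\|_X\le C\|f\|$ for $f=(0,f_2,f_3)$.
\item[(iii)] Locally uniformly in $M$, small $\lambda$ are not eigenvalues.
\item[(iv)] For fixed $\mu$, $\kappa$ and right state, no such $\lambda$ is an eigenvalue if $M-1$ is small.
\end{itemize}
\end{lemma}

\textbf{Proof}: (i) Put $|w|^2=\frac pv|\phi|^2+|\psi|^2+\frac{c_v}\theta|\zeta|^2$ and $\delta p=(R\zeta-p\phi)/v$. A mode at a constant state satisfies
$$
(\lambda-r)|w|^2+2r\re(\delta p\,\bar\psi)=\frac{r^2}{v}\Big(\mu|\psi|^2+\frac\kappa\theta|\zeta|^2\Big).
$$
The real part gives \eqref{rate}. If $r\ne0$ is imaginary, it gives $\psi=\zeta=0$, and then $\phi=0$ by the momentum equation. The case $r=0$ requires $\lambda=0$. So the limiting systems are hyperbolic. For $\lambda\to+\infty$ the exponents are asymptotic to $\lambda$, $\pm\sqrt{\lambda v/\mu}$ and $\pm\sqrt{\lambda c_vv/\kappa}$. This gives the dimensions, and the rest is the standard theory of exponential dichotomies.

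(ii) Write the resolvent equation in terms of $(\phi,\psi,\zeta)$. Differentiate the mass equation and eliminate $\psi''$ by the momentum equation. The result is
$$
\Big(\lambda-\partial_\xi+\frac P\mu\Big)\Big(\phi'-\frac V\mu\psi\Big)=O\big(|(\phi,\psi,\zeta,\psi',\zeta')|+|f|\big).
$$
Since $P>0$, we get $\|\phi'\|\le C(\|\phi\|+\|(\psi,\zeta)\|_{H^1}+\|f\|)$. The mass equation and the two parabolic equations give
$$
|\lambda|\,\|(\phi,\psi,\zeta)\|+\|(\psi'',\zeta'')\|\le C\big(\|(\phi,\psi,\zeta)\|_{H^1}+\|f\|\big).
$$
Interpolation now yields the estimate for large $|\lambda|$.

(iii) The Evans function extends analytically to $\lambda=0$, continuously in $M$. Its zero there is simple if the profile is a transversal connection and the inviscid (Lopatinski) stability condition holds \cite{GZ,MZ1}. A connection to a node is transversal. The inviscid condition says that $\ell(\bU_--\bU_+)\neq0$, where
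\begin{equation}\label{ell}
\ell(w)=\frac{(\gamma-1)(w_3-u_-w_2)-p_-w_1}{v_-}+\sqrt{\frac{\gamma p_-}{v_-}}\,w_2
\end{equation}
is the left eigenvector of the incoming characteristic at the left state. Since $\bU_--\bU_+=u_-(-1,1,p_-)$ and $p_--u_-=p_+$, this number is positive.

(iv) This is the theorem of Humpherys and Zumbrun \cite{HZ}. \hfill$\Box$

\

Since $\Theta'<0$, we may describe the perturbation by the displacement $y=-\zeta/\Theta'$ of the isotherms and by their velocity $s=\lambda y$. Put
$$
\hf=\phi+yV',\qquad \hp=\psi+yU',\qquad Y=(A,B,H,s,\hp),
$$
so that $\hf=B-\hp$.

\begin{lemma}\label{liso}
For $\lambda\ne0$ the eigenvalue problem is equivalent to
\begin{equation}\label{iso}
\begin{gathered}
A'=sU'-\lambda\hp,\qquad B'=sU'+\lambda\hf,\qquad H'=sc_v\Theta'-U'A,\\
s'=-\lambda\Big(q+\frac{\hf}{V}\Big),\qquad \hp'=U'(\tau-q),
\end{gathered}
\end{equation}
where
$$
q=\frac{H-P\hp}{Q},\qquad \tau=\frac{A+\hp+p\hf/V}{T}.
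$$
\end{lemma}

\textbf{Proof}: The first line is \eqref{eig}. Let $\delta T=\delta P-\delta p$. From $P'=U'$ and $Q'=c_v\Theta'-PU'$ we find $\delta Q+yQ'=Qq$ and $\delta T+yT'=T\tau$. On the other hand, logarithmic differentiation of $Q=-\kappa\Theta'/V$ and $T=-\mu U'/V$, with $\zeta+y\Theta'=0$, gives
$$
\frac{\delta Q+yQ'}{Q}=-y'-\frac{\hf}V,\qquad \frac{\delta T+yT'}{T}=\frac{\hp'}{U'}-y'-\frac{\hf}V .
$$
These are the last two equations. \hfill$\Box$

\

The last lemma is a form of the bifurcation theorem of Ize \cite{Ize}. We include a proof.

\begin{lemma}\label{lize}
Let $E=\bigoplus_{k\ge1}E_k$ be a complex vector space of finite dimension, and let the circle act on $E_k$ by $e^{ikt}$. Let $\mathbb D\subset\R^2$ be a closed rectangle. Let $F(a,z)\in E$ be continuous for $a\in\mathbb D$ and small $z\in E$, equivariant in $z$, and of the form $F=(L_k(a)z_k)_k+o(|z|)$ uniformly in $a$. Suppose that each $\det L_k$ has no zero on $\partial\mathbb D$, and that the winding numbers $n_k$ satisfy $\sum n_k/k\neq0$. Then $F$ has a zero with $|z|=r$ for every small $r>0$.
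\end{lemma}

\textbf{Proof}: Choose coordinates on $E$ with weights $k_1,\dots,k_d$. Substitute for $z$ the vector $(\eta_1^{k_1},\dots,\eta_d^{k_d})$ normalized to length $r$, where $\eta\in S^{2d-1}$. Then $z$ and $F(a,z)$ are sections of $\bigoplus\mathcal O(k_j)$ over $\mathbb{CP}^{d-1}$. Glue two copies of this bundle over $\mathbb D\times\mathbb{CP}^{d-1}$ by means of $(L_k)$ on $\partial\mathbb D$. If $F$ had no zero, then $F$ on one copy and $z$ on the other would give, after a small deformation, a nowhere vanishing section over $S^2\times\mathbb{CP}^{d-1}$. But each loop $L_k$ is homotopic to a diagonal one. Hence the bundle is a sum of line bundles, and its top Chern number is $\pm k_1\cdots k_d\sum n_k/k\ne0$. \hfill$\Box$

\section{Proof of Theorem \ref{th1}}

Let $\vartheta=1-\theta_+$ be so small that $\theta_+<1<\theta_-$. In the $(U,\Theta)$-plane, $T=0$ is the concave parabola $R\Theta=PV$, and $Q=0$ is an increasing curve. Within $0\le U\le u_-$ they meet the line $\Theta=1$ at $U=u_a$ and $U=u_b$, respectively, where
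$$
0<u_a<u_b<u_-,\qquad \Delta:=u_b-u_a .
$$
The part of $T=0$ with $\Theta\le1$ is the arc $0\le U\le u_a$. The parabola increases on it, that is,
\begin{equation}\label{super}
V-P\ge c\quad\text{near this arc.}
\end{equation}

Let $(V^0,U^0,\Theta^0)$, $\xi\ge0$, be the solution of \eqref{prof} with $\mu=0$ that runs along this arc and has $\Theta^0(0)=1$. The \emph{reduced system} is \eqref{dPQ}--\eqref{eig} for this profile, without the terms containing $\mu$ or $T$. By \eqref{super}, the relations $A=\delta p-\psi$ and $B=\phi+\psi$ determine $\phi$ and $\psi$. So it is a first order system for $Z=(A,B,H,\zeta)$.

For $\lambda>0$ its limit at $+\infty$ is hyperbolic, by the computation leading to \eqref{rate}. For large $\lambda$ the exponents are asymptotic to $\pm\sqrt{\lambda c_vv/\kappa}$ and $\lambda/(1\pm\sqrt{p/v})$. Hence the decaying solutions form a line, which is continuous in $\lambda$.

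\begin{lemma}\label{lred}
Let $\vartheta$ be small and $\lambda\ge1$. The reduced system has a decaying solution with $s(0)=1$. Let $A^0,B^0,H^0$ be its values at $\xi=0$, and put
$$
D(\lambda)=H^0-\Delta A^0-\frac{\Delta^2}{2}.
$$
Then $D$ is continuous, $D(1)>0$, and $D(\lambda)\to-\Delta^2/2$ as $\lambda\to\infty$.
\end{lemma}

\textbf{Proof}: In this proof the constants do not depend on $\vartheta$. The derivatives of the profile are $O(\vartheta)$, and $\Delta\le u_b\le C\vartheta$. By \eqref{TQ}, $|(\Theta^0)'(0)|\ge c\vartheta$. The equations for $w=(\phi,\psi,\zeta)$ are
$$
\lambda\phi-\phi'-\psi'=0,\qquad \lambda\psi-\psi'+(\delta p)'=0,
$$
$$
c_v(\lambda\zeta-\zeta')+p\psi'+(U^0)'\delta p+(\delta Q)'=0 .
$$
Multiply them by $p\phi/V^0$, $\psi$ and $\zeta/\Theta^0$, and integrate over $(0,\infty)$. The boundary terms that do not contain $\zeta$ are
$$
\frac{p}{2V^0}\phi^2+\frac12\psi^2+\frac p{V^0}\phi\psi .
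$$
This form is positive definite by \eqref{super}. The terms with derivatives of the profile are absorbed, because $\lambda\ge1$ and $\vartheta$ is small. Since $\delta Q=H-P\psi+c_v\zeta$, we obtain
\begin{equation}\label{en}
\lambda\|w\|^2+\|\zeta'\|^2+|w(0)|^2\le C|\zeta(0)|\big(|\zeta(0)|+|H(0)|\big).
\end{equation}
Thus $\zeta(0)\ne0$ for a nontrivial solution, and we can normalize $\zeta(0)=|(\Theta^0)'(0)|/\lambda$. Next,
$$
H(0)^2\le2\|H\|\,\|H'\|\le C\sqrt\lambda\,\big(\lambda\|w\|^2+\|\zeta'\|^2\big).
$$
With \eqref{en} this gives $|H^0|+|A^0|\le C\sqrt\lambda\,\zeta(0)\le C\vartheta/\sqrt\lambda$, and the limit of $D$ follows.

Finally, let $\lambda=1$ and $\vartheta\to0$. The coefficients converge uniformly to constants, so the decaying line converges to that of the constant system. The latter is spanned by a mode $e^{-r\xi}$ with $r>0$, for which $H=c_v\zeta/r$ by \eqref{eig}. Hence $H^0\ge c\vartheta$, and $D(1)\ge c\vartheta-C\vartheta^2>0$. \hfill$\Box$

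\

We now fix $\vartheta$, and $\lambda_1>1$ with $D(\lambda_1)<0$. In the rest of this section $\lambda\in[1,\lambda_1]$, constants are independent of $\alpha$ and $\lambda$, and $o(1)$ refers to $\alpha\to\infty$. Translate the profile so that
$$
\mu=\alpha^{-1/2}\quad\text{at }\xi=0 .
$$
Let $\mathcal S^\pm_\alpha(\lambda)\subset\R^5$ consist of the values $Y(0)$ of the solutions of \eqref{eig} that decay at $\pm\infty$.

\begin{proposition}\label{prop}
As $\alpha\to\infty$, uniformly for $\lambda\in[1,\lambda_1]$,
\begin{align}
\mathcal S^-_\alpha(\lambda)&\to\{H=\hp=0\},\label{Sm}\\
\mathcal S^+_\alpha(\lambda)&\to\big\{A=(A^0+\Delta)s,\ B=(B^0+\Delta)s,\ H=D(\lambda)s\big\}.\label{Sp}
\end{align}
\end{proposition}

Proposition \ref{prop} implies Theorem \ref{th1}. Indeed, for large $\alpha$ the space $\mathcal S_\alpha^-$ is a graph $(H,\hp)=\Gamma_\alpha(\lambda)(A,B,s)$ with $\Gamma_\alpha\to0$, and $(s,\hp)$ are coordinates on $\mathcal S_\alpha^+$. Consider the map $(s,\hp)\mapsto(H,\hp)-\Gamma_\alpha(A,B,s)$ on $\mathcal S_\alpha^+$. Its determinant is real and continuous in $\lambda$, and it converges uniformly to $D$. So it vanishes at some $\lambda\in(1,\lambda_1)$, which is an eigenvalue.

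The proposition follows from the next three lemmas. We start with the profile. Put
$$
\omega=-U'=\frac{VT}{\mu},\qquad g=\frac\omega Q,\qquad \nu=\frac{c_vV}{\kappa}.
$$
In this section $x=-\xi$, and a dot means $d/dx$. Note that $\mu$ increases with $x$.

\begin{lemma}\label{lshape}
For large $\alpha$ the following statements hold.
\begin{itemize}
\item[(i)] $Q\le C(\alpha\mu)^{-1/2}$. In particular, $(U,\Theta)(0)\to(u_b,1)$.
\item[(ii)] On $x\ge0$,
$$
c\le g\le C\Big(1+\sqrt{\frac\alpha\mu}\Big),\qquad \frac{|\dot T|}{T}\le\frac C\mu,\qquad
\frac{\dot\mu}\mu+\frac{|\dot\omega|}\omega\le C\sqrt{\frac\alpha\mu}.
$$
\item[(iii)] For fixed $N\ge1$, the point $x_N$ at which $\mu=N\alpha$ satisfies $x_N\le C_N$, and $T\ge c$ on $[0,x_N]$. Moreover $\sup_{x\ge0}\int_x^{x+1}\mu^{-1}\to0$.
\item[(iv)] For fixed $\eta\in(0,1]$, $\int_0^\eta Q^{-1}d\xi\le C\eta+o(1)$. On $\xi\ge\eta$, $\omega$ is bounded, $\alpha\mu$ and $\alpha T$ tend to zero uniformly, and the profile converges uniformly to $(V^0,U^0,\Theta^0)$.
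\end{itemize}
\end{lemma}

\textbf{Proof}: (i) By \eqref{prof}, $d(Q^2)/d\Theta=2c_vQ-2\kappa PT/\mu\ge-C/\mu$. Integrate from $\Theta$ to $\theta_-$, where $Q=0$.

(ii) Let $a=\dot\mu/\mu=\alpha VQ/(\kappa\Theta)$. By (i), $0<a\le C\sqrt{\alpha/\mu}$. From \eqref{prof},
\begin{equation}\label{om}
\dot Q=\nu Q-P\omega,\qquad \dot\omega=-a\omega+\frac{(V-P)\omega-R\dot\Theta}{\mu},
\end{equation}
and therefore
$$
\dot g=g\Big(Pg-\nu-a+\frac{V-P}\mu\Big)-\frac{RV}{\kappa\mu}.
$$
On the half-line where $\alpha\mu\ge1$, this gives $\dot g\ge p_+g^2-Cb(g+1)$ with $b=1+\sqrt{\alpha/\mu}$. The function $b$ decreases. So $g\le Cb$ on this half-line, since otherwise $g$ would blow up at a finite $x$.

Where $\mu$ exceeds a large constant, a small value of $g$ would force $\dot g\le-RV/(\kappa\mu)$ from there on. Then $g$ would reach zero, which is impossible. On the remaining part of $x\ge0$ we have $\Theta\to1$ and $Q\to0$. There $T\ge c$ by \eqref{TQ}, and $g\ge c$ again. Thus $\dot\Theta\le C\omega$ on $x\ge0$. It follows that $|\dot T|\le C\omega\le CT/\mu$, and \eqref{om} gives the bound on $\dot\omega$.

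(iii) Where $\alpha^{-1}\le\mu\le N\alpha$ we have $\Theta\to1$, so $T+Q\ge c$ by \eqref{TQ}. The bound $g\le Cb$ gives $T\le C_N\sqrt{\alpha\mu}\,Q$. Hence
\begin{equation}\label{low}
Q\ge\frac{c_N}{\sqrt{\alpha\mu}},\qquad dx=\frac{d\mu}{a\mu}\le\frac{C_N\,d\mu}{\sqrt{\alpha\mu}}\qquad\text{for }\alpha^{-1}\le\mu\le N\alpha .
\end{equation}
Integration yields $x_N\le C_N$ and $\int_0^{x_1}\mu^{-1}dx\le C\alpha^{-1/4}$. Beyond $x_1$ we have $\mu\ge\alpha$. The bound $T\ge c$ follows from (i).

(iv) Let $\xi_\alpha>0$ be the point where $\alpha\mu=1$. By \eqref{low}, $\xi_\alpha\to0$, $\int_0^{\xi_\alpha}Q^{-1}d\xi\le C\alpha^{-1/2}$ and $Q(\xi_\alpha)\ge c$. Since $Q'\ge-\nu Q$, we get $Q\ge c$ on $[\xi_\alpha,1]$. This proves the first claim. It also shows that $\Theta\le1-c\eta$ on $\xi\ge\eta/2$, so $\mu$ is exponentially small there.

At some point of $[\eta/2,\eta]$ we have $\omega\le2u_-/\eta$. As long as $\omega$ stays bounded, $T=\mu\omega/V$ is small, and \eqref{super} and \eqref{om} give $\omega'\le(C-c\omega)/\mu$. So $\omega\le C_\eta$ and $T\le C_\eta\mu$ on $\xi\ge\eta$. We can now pass to the limit in \eqref{prof}. The convergence is uniform up to $+\infty$ because the profiles are monotone. \hfill$\Box$

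\

The next lemma expresses the rigidity of the hot gas. Since $\dim\mathcal S_\alpha^-=3$, it proves \eqref{Sm}.

\begin{lemma}\label{lrear}
Every solution that decays at $\xi=-\infty$ satisfies
$$
|H(0)|+|\hp(0)|\le o(1)|Y(0)| .
$$
\end{lemma}

\textbf{Proof}: Put $G=A+\hp$, so that $\tau=(G+p\hf/V)/T$. By \eqref{iso} and \eqref{om},
\begin{gather}
\dot s=\lambda\Big(q+\frac{\hf}{V}\Big),\qquad \dot q=\nu(s-q)+g\,(2Pq-G-P\tau),\label{sq}\\
\dot{\hp}=\omega(\tau-q),\qquad \dot G=\lambda\hp+\omega(s+\tau-q),\qquad \dot{\hf}=-\lambda\hf+\omega(s-\tau+q).\label{G}
\end{gather}
Let $\mu_-=\mu(\theta_-)$, which tends to infinity with $\alpha$. By \eqref{rate}, the solution decays at least like $\exp(-cx/\sqrt{\mu_-})$. By Lemmas \ref{lprof} and \ref{lshape}(ii), $T$, $Q$ and $\omega$ decay no faster than $\exp(-Cx/\mu_-)$. So for each large $\alpha$ the functions $s$, $q$, $G/T$ and $\hf/T$ tend to zero as $x\to\infty$. Set
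$$
d=|Y(0)|>0,\qquad m=\sup_{x\ge0}\frac{|G|+|\hf|}{T}.
$$

\underline{Step 1.}\quad We claim that
\begin{equation}\label{s1}
\sup_{x\ge0}\,(|s|+|q|)\le C(d+m).
\end{equation}
Choose $K=C(d+m)$ larger than $d$, $2|\hf|/V$ and $|G+P\tau|/(2P)$. By \eqref{sq}, the quadrant $\{s>K,\ q>K\}$ is forward invariant, and $\dot s\ge\lambda K/2$ in it. So the solution never enters it.

Let $S=\max|s|$. Changing the sign of the solution if necessary, we may assume that $S=s(x_0)$. Where $s>K$ we have $q\le K$, hence $\dot s\le2\lambda K$. So if $x_0\le x_1$, then $S\le CK$. If $x_0>x_1$, then $\dot s(x_0)=0$ gives $|q(x_0)|\le K/2$, and $g\le C$ on $x\ge x_0$. As long as $|q|\le K$ and $s\ge S/2$, we have $\dot q\ge cS-CK$ and $|\dot s|\le CK$. If $S/K$ were large, the solution would thus enter the quadrant. Hence $S\le CK$ in both cases.

Where $q\ge K+S$ we have $\dot q\ge-2\nu q$. If $q/(K+S)$ were very large at some point, it would stay large on the following unit interval, and $s$ would increase there by more than $2S$. The same holds for $-q$. This proves \eqref{s1}.

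\underline{Step 2.}\quad By \eqref{G}, \eqref{s1} and Lemma \ref{lshape}(ii), the function $f=\hf/T$ satisfies $|\dot f+\lambda f|\le C(d+m)/\mu$. So Lemma \ref{lshape}(iii) gives
\begin{equation}\label{s2}
\sup_{x\ge0}|f|\le Cd+o(1)m .
\end{equation}
In the same way, on each fixed interval $[0,L]$,
\begin{equation}\label{s3}
|\hp-\hp(0)|+|G-G(0)-\lambda\hp(0)x|\le o(1)(d+m).
\end{equation}

\underline{Step 3.}\quad We claim that $m\le Cd$. Otherwise there is a sequence $\alpha\to\infty$ with $m=1$ and $d\to0$. By \eqref{s2}, $f\to0$ uniformly. We may therefore assume that $G/T$ attains its maximum $1+o(1)$ at a point $x_0$. By \eqref{s3} and Lemma \ref{lshape}(iii), $x_0>x_N$ eventually for each $N$. That is, $\mu(x_0)/\alpha\to\infty$.

Fix $L$, and let $\omega_0=\omega(x_0)$ and $T_0=T(x_0)$. On $[x_0,x_0+L]$, Lemma \ref{lshape}(ii) gives $\omega/\omega_0\to1$, $T/T_0\to1$ and $\dot\omega=o(\omega)$. In terms of the original unknown $\psi=\hp+\omega s/\lambda$, we have there
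$$
\dot\psi=\omega\Big(\tau+\frac{\hf}V\Big)+\frac{\dot\omega s}{\lambda}=\omega\Big(\frac GT+o(1)\Big),\qquad
T\,\frac{d}{dx}\frac GT=\lambda\psi+O(\omega).
$$
The second identity shows that $\psi(x_0)=O(\omega_0)$, so $\psi=O((1+L)\omega_0)$ on the interval. Since $\omega_0/T_0\to0$, it follows that $G/T=1+o(1)$ there. The first identity then gives $\psi\ge\omega_0(\frac12(x-x_0)-C)$. Consequently
$$
\frac GT(x_0+L)-\frac GT(x_0)\ge\frac{\omega_0}{T_0}\,(cL^2-CL),
$$
with $c$ and $C$ independent of $L$. For large $L$ this contradicts the choice of $x_0$.

\underline{Step 4.}\quad Now $|G|+|q|\le Cd$ on $x\ge0$. By \eqref{s3}, $L|\hp(0)|\le(C+o(1))d$ for every $L$. So $\hp(0)=o(d)$, and $H(0)=(Qq+P\hp)(0)=o(d)$. \hfill$\Box$

\begin{lemma}\label{lfront}
The convergence \eqref{Sp} holds.
\end{lemma}

\textbf{Proof}: Take a sequence $\alpha\to\infty$, a convergent sequence of values of $\lambda$, and solutions that decay at $+\infty$, normalized by
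\begin{equation}\label{norm}
\sup_{0\le\xi\le1}|Y|+\sup_{\xi\ge1}\,(|Z|+|\psi|)=1 .
\end{equation}
Both spaces in \eqref{Sp} have dimension $2$. So it suffices to show that, along a subsequence, $Y(0)$ has a nonzero limit in the space on the right.

\underline{Step 1.}\quad On $\xi\ge\eta$, Lemma \ref{lshape}(iv) shows that $\psi$, $Z$ and $Z'$ are bounded. By \eqref{dPQ},
\begin{equation}\label{fast}
A+\psi-\frac{R\zeta-P\phi}{V}=-\frac\mu V\psi'+\frac{\alpha T}{\Theta}\zeta .
\end{equation}
The right side tends to zero in distributions, because $\mu/V\to0$ in $C^1$ and $\alpha T\to0$. So a subsequence of $Z$ converges locally uniformly on $(0,\infty)$ to a solution $Z^*$ of the reduced system. This solution is bounded at $+\infty$, hence decaying.

The convergence is uniform on $\xi\ge1$. Otherwise, translation along points tending to $+\infty$ would give a nonzero bounded solution on $\R$ of the limiting reduced system. This is impossible, because that system is hyperbolic.

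\underline{Step 2.}\quad On $[0,\eta]$, Lemma \ref{lshape}(iv) and \eqref{iso} show that $s$ and $\Theta$ vary by $O(\eta)+o(1)$. Up to errors of this size, \eqref{iso} gives
$$
A=A(0)-s(0)j,\qquad B=B(0)-s(0)j,\qquad H=H(0)+A(0)j-\tfrac12s(0)j^2,
$$
where $j=U(0)-U(\xi)$. Let $\alpha\to\infty$ and then $\eta\to0$, so that $j(\eta)\to\Delta$. If $s_*=\lim s(0)$, then $Z^*$ is $s_*$ times the solution of Lemma \ref{lred}, and
$$
\lim\,(A,B,H)(0)=s_*\big(A^0+\Delta,\ B^0+\Delta,\ D(\lambda)\big).
$$

\underline{Step 3.}\quad Suppose that $Y(0)\to0$. Then $Z^*=0$. So $(A,B,H,s)\to0$ uniformly on $[0,1]$, and $Z\to0$ uniformly on $\xi\ge1$. On $[0,1]$ the last equation of \eqref{iso} reads
$$
\hp'=-\omega\Big(\frac{1-p/V}{T}+\frac PQ\Big)\hp+o(1)\,\omega\Big(\frac1T+\frac1Q\Big).
$$
By \eqref{super}, the first bracket is at least $c(1/T+1/Q)-C$. Since $\int\omega\,d\xi=u_-$, we get $\hp\to0$ uniformly on $[0,1]$. On $\xi\ge1$, \eqref{fast} reads $\mu\psi'=-(V-P)\psi+o(1)$, so $\psi\to0$ uniformly there. This contradicts \eqref{norm}. \hfill$\Box$

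\

This completes the proofs of Proposition \ref{prop} and Theorem \ref{th1}.

\section{Proof of Theorem \ref{th2}}

Since $\kappa/\mu$ is constant, the orbit of \eqref{prof} does not depend on the function $\mu$. With $U$ as the independent variable, \eqref{iso} takes the form
\begin{equation}\label{inU}
\frac{dY}{dU}=\Big(\mathcal A_0(U)+\lambda\frac{\mu}{VT}\mathcal A_1(U)\Big)Y,
\end{equation}
where $\mathcal A_0$ and $\mathcal A_1$ do not depend on $\mu$ either. We take four limits in turn:
$$
\varepsilon\to0,\qquad L\to\infty,\qquad\theta_1\to\theta_-,\qquad M\to\infty .
$$
In each of them the two subspaces to be intersected are analytic in the spectral parameter, and they converge locally uniformly in the open right half-plane. By Hurwitz's theorem, it suffices to find an isolated zero of the final determinant in that half-plane.

\underline{Step 1.}\quad Let $u_1$ be the value of $U$ at $\Theta=\theta_1$. As $\varepsilon\to0$, $\mu\to\mu_0$ uniformly away from $u_1$. The measure $\mu\,dU/(VT)$ acquires an atom at $u_1$, whose mass $l$ is a positive multiple of $L$. Put
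$$
\Lambda=\lambda l,\qquad z=e^{-\Lambda}.
$$
Across the atom, \eqref{inU} reduces to \eqref{iso} with $U'=\Theta'=0$ on a $\xi$-interval of length $l$. So, in passing from the cold side to the hot side, $\hp$ and $H$ are unchanged, while
\begin{equation}\label{atom}
A\mapsto A+\Lambda\hp,\qquad \hf\mapsto z\hf,\qquad s\mapsto s+\Lambda q+(1-z)\frac{\hf}V .
\end{equation}

\underline{Step 2.}\quad Let $L\to\infty$ with $\Lambda$ fixed. Then $\lambda\to0$ in the system for $\mu_0$, on both sides of the atom. Near $\xi=\pm\infty$ replace $s$ by $\rho=|U-u_\pm|s$. By Lemma \ref{lprof}, the coefficients of \eqref{iso} then converge exponentially. They are analytic in $\lambda$, also at $\lambda=0$.

At $\lambda=0$ each limiting matrix has the two eigenvalues of \eqref{prof} and a triple zero. For small $\lambda$ the latter splits into $\lambda/(1-a)+O(\lambda^2)$, where $a=0,\pm\sqrt{\gamma p/v}$ are the characteristic speeds. The fluxes of these three modes tend to the corresponding eigenvectors of the Euler system. We have $a<1$ in all cases except for $a=\sqrt{\gamma p_-/v_-}$. By the gap lemma \cite{GZ,MZ1}, the decaying subspaces therefore converge to the following spaces of solutions of \eqref{iso} with $\lambda=0$.
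\begin{itemize}
\item On the cold side, the solutions for which $(A,B,H)\to0$. They have
\begin{equation}\label{cold}
A=B=sU,\qquad H=s(Q+p_+U),
\end{equation}
and the values of $s$ and $\hp$ at $u_1$ are arbitrary.
\item On the hot side, the solutions for which $(A,B,H,\rho,\hp)$ is bounded and the limiting flux $(-B,A,H+u_-A)$ is annihilated by \eqref{ell}.
\end{itemize}

\underline{Step 3.}\quad Let $\theta_1\to\theta_-$, using $\rho=(u_--U)s$ on both sides. Define, at the left state,
$$
n=\frac{p_-}{v_-},\quad h=\sqrt{\frac\gamma n},\quad T_1=\lim\frac{T}{u_--U},\quad \chi=\lim\frac{Q}{p_-(u_--U)} .
$$
By \eqref{prof}, $c_v\,d\Theta/dU=p_-(1-\chi)>0$ there, and
\begin{equation}\label{ineq}
0<\chi<1,\qquad T_1=n-1+(\gamma-1)n(1-\chi)>n-1 .
\end{equation}
Put $j=(H-p_-\hp)/(p_-\chi)$. In the variable $\ln(u_--U)$, the limiting system on the hot side is
$$
\dot\rho=\rho,\quad \dot A=\dot B=-\rho,\quad \dot H=-p_-(1-\chi)\rho,\quad \dot{\hp}=j-\frac{A+\hp+n\hf}{T_1}.
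$$
The coefficient of $\hp$ in the last equation is $(n-1)/T_1-1/\chi<0$. So on bounded solutions $\dot{\hp}=N\rho/T_1$, with a fixed real number $N$ whose value we shall not need. The limits of $A$, $B$ and $H$ are $A+\rho$, $B+\rho$ and $H+p_-(1-\chi)\rho$. Hence the hot subspace converges to the space defined by
\begin{equation}\label{hot}
(\gamma-1)\frac H{p_-}+B+hA+K\rho=0,\qquad A+\hp+n\hf-T_1j+N\rho=0,
\end{equation}
where $K=1+h+(\gamma-1)(1-\chi)$. Put $b=sU$ in \eqref{cold}. By \eqref{atom}, the cold subspace, carried across the atom, converges to
\begin{equation}\label{cold2}
A=b+\Lambda\hp,\qquad \hf=z(b-\hp),\qquad H=p_+b,\qquad \rho=\Lambda j .
\end{equation}

\underline{Step 4.}\quad Let $M\to\infty$. Then $p_+/p_-\to0$ and $n\to2/(\gamma-1)$. The numbers $T_1$, $\chi$, $K$, $N$ are determined by the linearization of \eqref{prof} at the saddle. They are continuous functions of $\gamma$, $\mathrm{Pr}$ and $n$, and \eqref{ineq} persists in the limit. Since $\gamma\le2$, we now have
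$$
n\ge2,\qquad h\le1,\qquad nh>1,\qquad \hp=-\chi j .
$$
Substitution of \eqref{cold2} into \eqref{hot} gives
\begin{align*}
(h+z)b+\big[(K-h\chi)\Lambda-\chi+\chi z\big]j&=0,\\
(1+nz)b+\big[(N-\chi)\Lambda-T_1-\chi+n\chi z\big]j&=0 .
\end{align*}
Up to sign, the determinant is
$$
\mathcal D(\Lambda)=d_0\Lambda+e_0+(d_1\Lambda+e_1)e^{-\Lambda},
$$
where $e_1$ is real and
$$
d_0=K-hN,\qquad d_1=nK-N-\chi(nh-1),\qquad e_0=h(T_1+\chi)-\chi .
$$
By \eqref{ineq},
$$
e_0>nh-1>0,\qquad \mathcal D(0)=(1+h)\big(T_1-\chi(n-1)\big)>0 .
$$

If $d_0<0$, then $\mathcal D$ has a positive real zero. If $d_0\ge0$, then $N\le K/h$, and
$$
d_1-d_0=(n-1)K-(1-h)N-\chi(nh-1)\ge\Big(\frac Kh-\chi\Big)(nh-1)>0 .
$$
In this case write $\mathcal D=0$ as $e^\Lambda=F(\Lambda)$, with $F=-(d_1\Lambda+e_1)/(d_0\Lambda+e_0)$. As $\Lambda\to\infty$, $|F|\to d_1/d_0\in(1,\infty]$ and $F'/F\to0$. For a large integer $k$, the map $\Lambda\mapsto2\pi ik+\log F(\Lambda)$ is thus a contraction of the disc $|\Lambda-2\pi ik|\le k$. Its fixed point is a zero of $\mathcal D$ with $\re\Lambda=\ln|F(\Lambda)|>0$. Theorem \ref{th2} is proved. \hfill$\Box$

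\section{Proof of Theorem \ref{th3}}

For $w=\bU-\bar\bU$, the system \eqref{ns} reads
\begin{equation}\label{pert}
w_t=\cL w+\partial_\xi\mathcal N(w).
\end{equation}
The first component of $\mathcal N$ vanishes. The other two are analytic in $w$, affine in $(w_2',w_3')$, and do not contain $w_1'$. Since $H^1$ is an algebra, $\mathcal N:X\to H^1$ is a convergent power series that begins with quadratic terms. By Cauchy products, $\mathcal N$ acts on power series and on Fourier series with coefficients in $\ell^1(X)$. For small arguments,
\begin{equation}\label{quad}
\|\mathcal N(w)-\mathcal N(\tilde w)\|_{\ell^1(H^1)}\le C\big(\|w\|_{\ell^1(X)}+\|\tilde w\|_{\ell^1(X)}\big)\|w-\tilde w\|_{\ell^1(X)} .
\end{equation}
By Lemma \ref{lspec}, the nonzero eigenvalues in $\re\lambda\ge0$ are finite in number. Locally uniformly in $M$, they stay away from $0$ and $\infty$.

\underline{Step 1.}\quad We prove (i). Let $\lambda$ be an eigenvalue of largest real part at $M=M_0$. We look for
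$$
w=\sum_{j,k\ge0,\ j+k\ge1}e^{(j\lambda+k\bar\lambda)t}w_{jk},\qquad w_{kj}=\overline{w_{jk}},
$$
where $w_{10}$ is a small eigenfunction. For $j+k\ge2$, the number $j\lambda+k\bar\lambda$ is not an eigenvalue, and \eqref{pert} becomes
$$
w_{jk}=(j\lambda+k\bar\lambda-\cL)^{-1}\partial_\xi\mathcal N(w)_{jk}.
$$
By Lemma \ref{lspec}(ii) and \eqref{quad}, this is a contraction in $\ell^1(X)$. We obtain a solution on $t\le0$ with
$$
w=2\re(e^{\lambda t}w_{10})+O(e^{2t\re\lambda}).
$$
If $\lambda$ is real, we take $w_{10}$ real. The span of $w_{10}$ and $w_{01}$ does not contain $\bar\bU'\in\ker\cL$. So $\bar\bU+w(t)$ is not a translate of $\bar\bU$ when $t$ is very negative. A shift in time gives (i).

\underline{Step 2.}\quad We prove (ii). Let $M_*$ be the infimum of the set of spectrally unstable Mach numbers. This set is open, so it does not contain $M_*$. By Lemma \ref{lspec}(iv), $M_*\in(1,M_0)$.

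By Lemma \ref{lprof}, $\cL$ is an analytic family in $M$. Near each $\bar M$, the eigenvalues issuing from nonzero imaginary ones are therefore given by finitely many Puiseux series \cite{Kato},
\begin{equation}\label{puis}
\lambda=\sum_{j\ge0}a_j(M-\bar M)^{j/k}.
\end{equation}
On each side of $\bar M$, the real part of a branch either vanishes identically or has a strict sign. Call an open interval \emph{neutral} if $\cL$ has a nonzero imaginary eigenvalue for each $M$ in it. We claim that no neutral interval has its left endpoint at or below $M_*$.

Otherwise, let $\bar M\in(1,M_*]$ be the infimum of such endpoints. By the alternative just stated, some branch \eqref{puis} is imaginary to the right of $\bar M$. Choosing the positive root there, we see that all $a_j$ are imaginary. Suppose that a noninteger exponent occurs, and let $j/k$ be the first one. For $M<\bar M$, take the two determinations $e^{\pm i\pi/k}|M-\bar M|^{1/k}$ of the root. They give eigenvalues whose real parts are asymptotic to
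$$
\mp\operatorname{Im}(a_j)\sin(\pi j/k)\,|M-\bar M|^{j/k}.
$$
One of them is positive, contrary to the definition of $M_*$. So the branch is analytic in $M$. Then it is imaginary to the left of $\bar M$ as well, which contradicts the choice of $\bar M$.

Consequently, all branches at $M_*$ lie in $\re\lambda<0$ for $M$ slightly below $M_*$, and they lie off the imaginary axis for $M$ slightly above $M_*$. By the definition of $M_*$, at least one of them enters $\re\lambda>0$. It issues from a point $i\Omega_*\ne0$, and we may take $\Omega_*>0$ by conjugation.

\underline{Step 3.}\quad We prove (iii). For $(\Omega,M)$ near $(\Omega_*,M_*)$ we look for
$$
w=\sum_{k\in\mathbb Z}e^{ik\Omega t}w_k,\qquad w_{-k}=\overline{w_k},\qquad (w_k)\in\ell^1(X).
$$
Write $\cL=\partial_\xi\mathcal M$, where $-\mathcal M$ is the linearized flux. It suffices to solve
\begin{equation}\label{modes}
\mathcal Mw_0=-\mathcal N(w)_0,\qquad (ik\Omega-\cL)w_k=\partial_\xi\mathcal N(w)_k\quad(k\ge1).
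\end{equation}
The first component of the equation for $w_0$ expresses the volume by the velocity. The other two form the inhomogeneous linearization of \eqref{prof}. This has exponential dichotomies on both half-lines, and every homogeneous solution decays at $+\infty$. So for data in $H^1$ it has a unique solution in $H^2$ orthogonal to $\bar\bU'$. The solution operator is bounded and continuous in $M$.

For $k\ge1$, let $E_k$ be the generalized eigenspace of $ik\Omega_*$ at $M=M_*$. Only finitely many $E_k$ are nontrivial. For nearby $M$, the Riesz projection identifies $E_k$ with the corresponding spectral subspace, on which $\cL$ acts as a matrix $J_k(M)$. On the spectral complements, the operators $ik\Omega-\cL$ have inverses that are continuous in $(\Omega,M)$. By Lemma \ref{lspec}(ii), these are bounded uniformly in $k$ on the right-hand sides in \eqref{modes}.

Prescribe the components $z=(z_k)\in\bigoplus E_k$ of $w$. By \eqref{quad}, all equations in \eqref{modes} except their $E_k$ components can be solved by contraction. The solution has size $O(|z|)$, is continuous in $(\Omega,M,z)$, and is equivariant under time shifts. The remaining equations are
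\begin{equation}\label{bif}
\big(ik\Omega-J_k(M)\big)z_k+O(|z|^2)=0 .
\end{equation}

Let $\mathbb D=\{|\Omega-\Omega_*|\le\eta,\ |M-M_*|\le\eta'\}$ with $0<\eta'\ll\eta\ll1$. By Step 2, $\det(ik\Omega-J_k(M))$ does not vanish on $\partial\mathbb D$. With a suitable orientation, its winding number $n_k$ is the number of eigenvalues that enter $\re\lambda>0$ at $ik\Omega_*$. Thus $n_k\ge0$ for all $k$, and $n_1>0$. By Lemma \ref{lize}, \eqref{bif} has solutions with $(\Omega,M)\in\mathbb D$ and arbitrarily small $z\neq0$. Shrinking $\mathbb D$, we obtain the sequence of periodic solutions.

Finally, suppose that \eqref{noconv} fails. By periodicity, $\bU_n(\cdot,t)$ is then a translate of $\bar\bU_n$ for every $t$. The equation $v_t=u_x$ forces this translate to move with speed $\sigma_n$. So $w_n$ does not depend on $t$, which contradicts $z\ne0$. The proof of Theorem \ref{th3} is complete. \hfill$\Box$

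\end{document}
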